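\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PE}{\mathsf{P}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title{Finite time collapse for a system coupling the Navier-Stokes system with an elastic tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a viscous incompressible fluid filling a three-dimensional periodic tube whose radius obeys a beam equation, with or without damping. In the planar version of this model, the beam never reaches the opposite wall. We show that the tube behaves differently. For all values of the physical constants, with the no-slip condition and no external force, there are smooth data for which the tube closes at a finite time $T$, with a minimal radius equivalent to $c(T-t)^2$. We also prove that, for axisymmetric flows without swirl of any size, closing is the only possible singularity. The key step is an estimate of the time-differentiated system which holds up to the collapse with only a logarithmic loss.
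\end{abstract}

\tableofcontents

\section{Introduction}
This article deals with the flow of a viscous fluid inside an elastic tube. The model is the three-dimensional counterpart of the fluid-beam system of Badra and Takahashi \cite{BT1,BT2}. We set $\I=\mathbb{R}/2\pi\mathbb{Z}$ and write points as $(x_h,z)\in\mathbb{R}^2\times\I$, with $r=|x_h|$. The radial and axial unit vectors are $e_r$ and $e_3$. For a radius $R:\I\to(0,\infty)$, the fluid domain and the wall are
$$
\F_R=\{r<R(z)\},\qquad \Gamma_R=\{r=R(z)\}.
$$
A prime denotes the derivative in $z$. The velocity $u$, the pressure $p$ and the radius $R$ satisfy
\begin{equation}\label{sys}
\left\{\begin{array}{c}
\partial_t u+(u\cdot\nabla)u-\div\mathbb{T}(u,p)=0,\quad \div u=0\quad\text{in }\F_{R(t)},\\[1mm]
u=R_t\,e_r\quad\text{on }\Gamma_{R(t)},\\[1mm]
mR_{tt}+\alpha_1R''''-\alpha_2R''+\alpha_3(R-R_*)-\gamma R_t''
=-R\,\big[\mathbb{T}(u,p)(e_r-R'e_3)\big]_{|r=R}\cdot e_r,
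\end{array}\right.
\end{equation}
with the initial conditions
\begin{equation}\label{init}
R(0)=R^0,\qquad R_t(0)=R^1,\qquad u(0)=u^0.
\end{equation}
Here $\mathbb{T}(u,p)=2\nu D(u)-pI_3$, where $D(u)$ is the symmetric gradient, and
$$
\nu,\ m,\ \alpha_1>0,\qquad \alpha_2,\ \alpha_3,\ R_*,\ \gamma\geq0 .
$$
The wall is undamped when $\gamma=0$. The period and the density of the fluid have been normalized by a change of units.

All vector fields in this article are \emph{axisymmetric without swirl}: $u=u_r(r,z)e_r+u_3(r,z)e_3$. We call a field \emph{even} if $u_r$ is even and $u_3$ is odd in $z$. Data and solutions are even if all their components are. Our hypotheses on the data are
\begin{equation}\label{data}
\begin{gathered}
R^0\in H^4(\I),\quad R^0>0,\quad R^1\in H^2(\I),\quad u^0\in H^2(\F_{R^0}),\\
\div u^0=0,\qquad u^0=R^1e_r\ \text{ on }\Gamma_{R^0}.
\end{gathered}
\end{equation}
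We identify functions on $\F_R$ with functions on the unit cylinder $\F_1$ through $y=x_h/R(z)$. A \emph{strong solution} on $[0,T]$ is a solution, in the variational sense \eqref{var}, such that $R>0$ on $[0,T]\times\I$ and
\begin{equation}\label{class}
\begin{gathered}
R\in W^{1,\infty}(0,T;H^2(\I))\cap W^{2,\infty}(0,T;L^2(\I)),\qquad \gamma R\in H^2(0,T;H^1(\I)),\\
u\in H^1(0,T;H^1(\F_1))\cap W^{1,\infty}(0,T;L^2(\F_1)).
\end{gathered}
\end{equation}
Such a solution satisfies \eqref{sys} almost everywhere (Remark \ref{Rreg}).

Our first result says that only the geometry can stop the evolution.

\begin{Theorem}\label{T1}
Assume \eqref{data}. Then \eqref{sys}--\eqref{init} has a unique maximal strong solution, defined on an interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $\min_\I R(t,\cdot)\to0$ as $t\to T_{\max}$.
\end{Theorem}

Our main result is that this does happen.

\begin{Theorem}\label{T2}
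For every choice of the constants, there exist even $C^\infty$ data satisfying \eqref{data} for which $T=T_{\max}$ is finite. As $t\to T$:
\begin{enumerate}
\item $R(t)$ converges in $C^2(\I)$ to a function $R_T$ with $R_T(0)=0$ and $R_T(z)\geq z^2/10$ for $|z|\leq\pi$;
\item there are $c_1,c_2>0$ such that
\begin{equation}\label{rate}
\min_\I R(t,\cdot)=R(t,0)\sim c_1(T-t)^2,\qquad \|\nabla u(t)\|_{L^\infty}\geq c_2(T-t)^{-2}.
\end{equation}
\end{enumerate}
The same holds for all even data satisfying \eqref{data} that are close enough to these in $H^4(\I)\times H^2(\I)\times H^2(\F_1)$.
\end{Theorem}

\begin{Remark}
Systems of this type were introduced to describe blood flow in a vessel \cite{QTV}. Most of the large data theory concerns the planar version, in which the beam lies above a flat bottom. For $\gamma>0$, Grandmont and Hillairet \cite{GH} proved that strong solutions are global and that there is no contact. For $\gamma=0$, local existence is due to Badra and Takahashi \cite{BT1,BT2}, regularity up to a possible contact to Schwarzacher and Su \cite{SS}, and the absence of contact to Liu \cite{Liu}. Theorem \ref{T2} shows that the no-contact theorems of \cite{GH,Liu} are both false for the tube.

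In three dimensions, weak solutions are known to exist until the geometry possibly degenerates: see Muha and \v{C}ani\'c \cite{MC} for a tube and Lengeler and R\r{u}\v{z}i\v{c}ka \cite{LR} for general shells. Local strong solutions for undamped shells are obtained in \cite{BMSS}. Tawri and Ward \cite{TW} proved contact for a beam under Navier slip conditions and prescribed inflow and outflow data. To our knowledge, Theorem \ref{T2} is the first result in which an unforced wall with bending stiffness squeezes out an incompressible no-slip fluid in finite time.
\end{Remark}

\begin{Remark}
The mechanism is the following. Near a parabolic neck of width $h$, the viscous force is of order $h^{-3/2}|\dot h|$ in a channel, but only $h^{-1/2}|\dot h|$ in a tube. A bounded elastic force therefore closes the tube, with $\sqrt h$ decreasing linearly (see \eqref{ode}). For \emph{rigid} bodies, collisions due to an integrable drag were found by G\'erard-Varet and Hillairet \cite{GVH} and by Hillairet and Takahashi \cite{HT}. Here the shape is an unknown. The difficulty is to show that the fluid neither flattens the neck nor cancels the force acting on it.

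We borrow three tools: the differentiation of the coupled system in time from \cite{SS}, test fields with a Poiseuille profile from \cite{GVH,GH}, and the vorticity estimate of \cite{Lad,UY}. Our collapsing data have an initially thin neck. We do not treat stability under non-symmetric perturbations, nor continuation after the collapse.
\end{Remark}

The article is organized as follows. In Section \ref{S2} we write the system in a fixed cylinder. Section \ref{S3} introduces operators which transport test fields from one geometry to another. We use them in Section \ref{S4} to differentiate the system in time, and we prove Theorem \ref{T1} in Section \ref{S5}. Section \ref{S6} contains the estimates that are uniform in the width of the neck. Theorem \ref{T2} is proved in Section \ref{S7}, with the data constructed in Appendix \ref{SA}.

\section{Functional setting and change of variables}\label{S2}
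\subsection{Inequalities in a tube}
Integrals over $\F_R$ are taken with respect to $r\,dr\,dz$, and $\langle\cdot,\cdot\rangle$ is the corresponding scalar product. We write $\|\cdot\|$ for the $L^2$ norm on $\F_R$ or on $\I$, and $X\lesssim Y$ for $X\leq CY$. We set
$$
\mathbf X_R=\{\varphi\in H^1(\F_R)\ ;\ \varphi_3=0\text{ on }\Gamma_R\},\qquad
\mathbf V_R=\{\varphi\in\mathbf X_R\ ;\ \div\varphi=0\},\qquad
a(\varphi,\psi)=2\nu\langle D\varphi,D\psi\rangle .
$$
With $\varphi\in\mathbf X_R$ we associate four functions of $z$: its trace, its flux, and two norms on cross-sections,
$$
Z_\varphi=\varphi_r|_{r=R},\qquad q_\varphi=\int_0^R\varphi_3\,r\,dr,\qquad
s_\varphi^2=\int_0^R|\varphi|^2r\,dr,\qquad n_\varphi^2=\int_0^R|\nabla\varphi|^2r\,dr .
$$
We also put $[\varphi]=\|s_\varphi\|_{L^\infty}+\|s_\varphi/R\|_{L^1}$.

\begin{Lemma}\label{L21}
For $\varphi,\psi\in\mathbf X_R$ and $|\theta|\leq1$, with constants depending only on $\|R\|_{W^{1,\infty}}$,
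\begin{gather}
s_\varphi\lesssim Rn_\varphi,\qquad |Z_\varphi|\leq n_\varphi,\qquad |q_\varphi|\lesssim Rs_\varphi,\qquad
[\varphi]+\|\varphi\|_{L^6}\lesssim\|\nabla\varphi\|,\label{slice}\\
\int_{\F_R}|\varphi|\,|g|\,|\psi|\lesssim\|\nabla\varphi\|\,\|R^\theta g\|\,\|R^{1/2-\theta}\nabla\psi\|.\label{conv}
\end{gather}
If $\varphi,\psi\in\mathbf V_R$, then
\begin{equation}\label{korn}
a(\varphi,\psi)=\nu\langle\nabla\varphi,\nabla\psi\rangle-\nu\int_\I Z_\varphi Z_\psi,\qquad
a(\varphi,\varphi)\geq\frac{2\nu}{3}\|\nabla\varphi\|^2 .
\end{equation}
\end{Lemma}
\begin{proof}
The first bound follows from $\varphi_3|_{r=R}=0$ and $|\varphi_r|\leq r|\nabla\varphi|$, and the third from the Cauchy-Schwarz inequality. For the second,
\begin{equation}\label{Z2}
Z_\varphi^2=\int_0^R2\varphi_r\partial_r\varphi_r\,dr\leq\int_0^R\big(|\partial_r\varphi_r|^2+|\varphi_r/r|^2\big)r\,dr\leq\int_0^R|D\varphi|^2r\,dr .
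\end{equation}
Since $(s_\varphi^2)'=2\int_0^R\varphi\cdot\partial_z\varphi\,r\,dr+RR'Z_\varphi^2=O(n_\varphi^2)$, we get the bound on $[\varphi]$.

Cut $\I$ into intervals such that, on each one, the length and the values of $R$ are comparable to a single number $\varrho$. After dilation, the corresponding piece $\mathcal O$ of $\F_R$ is uniformly bi-Lipschitz to a unit cylinder. Hence $\|\varphi\|_{L^p(\mathcal O)}\lesssim\varrho^{3/p-1/2}\|\nabla\varphi\|_{L^2(\mathcal O)}$ for $p=4,6$. Summing over the pieces gives the $L^6$ bound and \eqref{conv}.

Finally, if $\div\varphi=0$, then
$$
r\,\nabla\varphi:(\nabla\varphi)^*=-\partial_r(\varphi_r^2)-2\big[\partial_r(r\varphi_r)\partial_z\varphi_3-\partial_z(r\varphi_r)\partial_r\varphi_3\big].
$$
The Jacobian has zero integral in $dr\,dz$, because $\varphi_3$ vanishes on the wall and $r\varphi_r$ on the axis. Thus $2\|D\varphi\|^2=\|\nabla\varphi\|^2-\|Z_\varphi\|^2$, and \eqref{korn} follows by polarization and \eqref{Z2}.
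\end{proof}

A field $\varphi\in\mathbf V_R$ has the stream function
$$
\Psi_\varphi=r^2\M\varphi_3,\qquad\text{where}\quad \M g(x_h,z)=\int_0^1g(\tau x_h,z)\,\tau\,d\tau .
$$
This means that $r\varphi_3=\partial_r\Psi_\varphi$ and $r\varphi_r=-\partial_z\Psi_\varphi$. In particular $q_\varphi'=-RZ_\varphi$. On each cross-section, the $L^2$ norms of $\M g$ and $\nabla\M g$ are bounded by those of $g$ and $\nabla g$.

For functions $f$ and $q$ of $z$, the fields with stream functions $f\Psi_\varphi$ and $qB$, where $B=2|y|^2-|y|^4$, are
\begin{equation}\label{pois}
f\star\varphi=f\varphi-f'(\M\varphi_3)x_h,\qquad
\Po_Rq=\frac{4q}{R^2}(1-|y|^2)(e_3+R'y)-\frac{q'}{R}(2-|y|^2)y .
\end{equation}
The Poiseuille field $\Po_Rq$ has flux $q$ and trace $-q'/R$. Differentiating its expression gives
\begin{equation}\label{npois}
n_{\Po_Rq}\lesssim|q|\Big(\frac1{R^2}+\frac{|R''|}{R}\Big)+\frac{|q'|}{R}+|q''| .
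\end{equation}

\subsection{The system in the unit cylinder}
A dot denotes the time derivative at fixed $(y,z)$. We set
$$
b=R_t/R,\qquad \omega=|b|+R|b'|,\qquad \widetilde u=u-R_t\,y .
$$
Then $\partial_tu+u\cdot\nabla u=\dot u+\widetilde u\cdot\nabla u$. The field $\widetilde u$ vanishes on the wall and $\div\widetilde u=-2b$. Moreover,
\begin{equation}\label{dot}
\frac{d}{dt}\langle f,g\rangle=\langle\dot f,g\rangle+\langle f,\dot g\rangle+2\langle bf,g\rangle,\qquad
(\nabla f)^{\textstyle\cdot}=\nabla\dot f-\nabla f\,\nabla(bx_h),\qquad|\nabla(bx_h)|\lesssim\omega .
\end{equation}
Let
$$
e_0(\xi,Z)=\int_\I\alpha_1\xi''Z''+\alpha_2\xi'Z'+\alpha_3\xi Z,\qquad e(R,Z)=e_0(R-R_*,Z).
$$
The variational form of \eqref{sys} is: $u(t)\in\mathbf V_{R(t)}$, $Z_u=R_t$, and for almost every $t$,
\begin{equation}\label{var}
\langle\dot u+\widetilde u\cdot\nabla u,\varphi\rangle+a(u,\varphi)+\int_\I\big(mR_{tt}Z_\varphi+\gamma R_t'Z_\varphi'\big)+e(R,Z_\varphi)=0
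\qquad(\varphi\in\mathbf V_{R(t)},\ Z_\varphi\in H^2(\I)).
\end{equation}
Taking $\varphi=u$ gives
\begin{equation}\label{energy}
a(u,u)+\gamma\|R_t'\|^2=-\langle\dot u+bu,u\rangle-m\int_\I R_{tt}R_t-e(R,R_t)=-\frac{d\mathcal E}{dt},
\end{equation}
where $2\mathcal E=\|u\|^2+m\|R_t\|^2+e_0(R-R_*,R-R_*)$. The quantity $\int R^2$ is conserved. Hence
\begin{equation}\label{apriori}
\sup_t\big(\|u\|+\|R_t\|+\|R\|_{H^2}\big)+\int\|\nabla u\|^2dt\leq C,\qquad
\|R(t)-R(\tau)\|_{L^\infty}\leq C|t-\tau|^{3/4},
\end{equation}
where $C$ depends only on $\|u^0\|+\|R^1\|+\|R^0\|_{H^2}$.

\begin{Remark}\label{Rreg}
Let $(R,u)$ be a strong solution. Testing \eqref{var} with Poiseuille fields and using \eqref{npois} gives $|\int R''Z''|\leq C\|Z\|_{H^1}$ whenever $\int RZ=0$. Adding a constant to $Z$ removes this restriction. So $R\in L^\infty(0,T;H^3)$, and therefore $R\in C^0([0,T];C^2)$.

By averaging over rotations and reflections, \eqref{var} also holds for all compactly supported solenoidal fields, without symmetry. The regularity theory of the Stokes system, in $L^{3/2}$ and then in $L^2$, gives $u(t)\in H^2$ and a pressure $p(t)\in H^1$. The wall equation then holds up to a multiple of $R$, which fixes the additive constant in $p$.
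\end{Remark}

\section{Transport of the test fields}\label{S3}
We fix a smooth even function $\vartheta\geq0$ on $\I$, not identically zero, which vanishes on $[-1,1]$. We set
$$
c_R(Z)=\int_\I RZ\Big/\int_\I R\vartheta .
$$
Let $R\in H^2(\I)$ be positive and let $v\in\mathbf V_1$. Since $\int R'q_v=\int RZ_v$, there is a unique periodic function $I$ such that
$$
I'=R'q_v-c_R(Z_v)R\vartheta,\qquad \int_\I I/R=0 .
$$
We let $T_Rv\in\mathbf V_R$ be the field whose stream function, in the variables $(y,z)$, is $R\Psi_v-IB$. Explicitly,
\begin{equation}\label{defT}
T_Rv=S_R(R\star v-\Po_1I),\qquad S_Rw=\frac{w_r}{R}\,e_r+\frac{w_3}{R^2}(e_3+R'y).
\end{equation}
If $R$ is even, then $T_R$ commutes with the reflection $z\mapsto-z$. The purpose of this definition is that the trace of $T_Rv$ depends on $R$ only through one scalar.

\begin{Lemma}\label{L31}
The operator $T_R$ is an isomorphism from $\mathbf V_1$ onto $\mathbf V_R$, and $Z_{T_Rv}=Z_v-c_R(Z_v)\vartheta$. The map $R\mapsto T_R$ is smooth from the positive functions of $H^2(\I)$ into $\mathcal L(\mathbf V_1,H^1(\F_1))$, and from those of $H^1(\I)$ into $\mathcal L(\mathbf V_1,L^2(\F_1))$. The corresponding bounds depend only on the norm of $R$ and on $\min R$.

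If $\varphi=T_Rv$ and $f=\xi/R$, then
\begin{equation}\label{defK}
DT_R[\xi]v=\K(f,\varphi):=-f\varphi_3e_3+f'(\varphi_3-\M\varphi_3)x_h-\Po_Rk,
\end{equation}
where
\begin{equation}\label{defk}
k'=f'q_\varphi-cR\vartheta,\qquad\int_\I k/R=0,\qquad c=\frac{\int f'q_\varphi}{\int R\vartheta}=\frac{\int\xi Z_\varphi}{\int R\vartheta}.
\end{equation}
The trace of $\K(f,\varphi)$ is $-c\vartheta$. Finally, with $\omega_f=|f|+R|f'|$,
\begin{equation}\label{second}
\big|D^2T_R[\xi,\xi]v+\Po_RI_2\big|\lesssim\omega_f^2|\varphi|+\omega_f|\K(f,\varphi)|,\qquad
I_2'=2c\Big(\frac{\int\xi\vartheta}{\int R\vartheta}R-\xi\Big)\vartheta .
\end{equation}
The constant in \eqref{second} depends only on $\|R\|_{W^{1,\infty}}$. If $R,\xi,\varphi$ are even, then $k$ and $I_2$ are odd.
\end{Lemma}
\begin{proof}
The flux of $\varphi$ is $q_\varphi=Rq_v-I$. Its derivative gives the formula for the trace. Conversely, let $\varphi\in\mathbf V_R$. We recover $Z_v$ as the function of mean zero in $Z_\varphi+\mathbb R\vartheta$, then $q_v$ from $q_v'=-Z_v$ and $\int q_v=\int q_\varphi/R$. We then get $I=Rq_v-q_\varphi$ and $\Psi_v=(\Psi_\varphi+IB)/R$.

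Functions of $H^1(\F_1)$ are bounded in $z$ with values in $L^2$ of the disc. Hence $L^2(\I)\cdot H^1(\F_1)\subset L^2(\F_1)$ and $H^1(\I)\cdot H^1(\F_1)\subset H^1(\F_1)$. With \eqref{defT}, this gives the bounds and the smoothness.

Let $I_1,I_2$ be the first two variations of $I$ in the direction $\xi$. The first variation of $c_R(Z_v)$ is $c$. That of the stream function is
$$
\xi\Psi_v-I_1B=f\Psi_\varphi-kB,\qquad k=I_1-fI,
$$
and differentiating the definition of $I$ gives \eqref{defk}. The second variation of the stream function is $-I_2B$, with $I_2'$ as stated. On the other hand,
$$
DS_R[\xi]S_R^{-1}\varphi=-f\varphi-f\varphi_3e_3+f'\varphi_3x_h,\qquad |D^2S_R[\xi,\xi]S_R^{-1}|\lesssim\omega_f^2 .
$$
The Leibniz rule now gives \eqref{defK} and \eqref{second}.
\end{proof}

\begin{Lemma}\label{L32}
Let $\varphi\in\mathbf V_R$, $\psi\in\mathbf X_R$ and $f=\xi/R$. With constants depending only on $\|R\|_{W^{1,\infty}}$ and on a lower bound for $\int R\vartheta$,
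\begin{equation}\label{nK}
n_{\K(f,\varphi)}\lesssim\omega_fn_\varphi+\big(|\xi''|+|fR''|\big)s_\varphi+|k|\Big(\frac1{R^2}+\frac{|R''|}{R}\Big)+|c| .
\end{equation}
Assume moreover that $R,\xi,\varphi$ are even, or let the constant also depend on $\min R$. Then
\begin{equation}\label{tri}
|\langle\K(f,\varphi),\psi\rangle|\lesssim\|\xi\|\,\big(\|\nabla\varphi\|[\psi]+[\varphi]\|\nabla\psi\|\big).
\end{equation}
In particular the left-hand side extends to $\xi\in L^2(\I)$.
\end{Lemma}
\begin{proof}
The first two terms of \eqref{defK} contribute $\omega_fn_\varphi+R|f''|s_\varphi$ to \eqref{nK}. By \eqref{defk} and \eqref{slice}, $|k'|/R+|k''|$ is bounded by the same quantity plus $|c|$. We conclude with \eqref{npois} and $Rf''=\xi''-2f'R'-fR''$.

We turn to \eqref{tri}. The first term of \eqref{defK} contributes at most $\int|f|s_\varphi s_\psi\lesssim\int|\xi|n_\varphi s_\psi$. The second contributes $-\int fG'$, where
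$$
G=\int_0^R(\varphi_3-\M\varphi_3)\,x_h\cdot\psi\,r\,dr .
$$
Differentiating in the variables $(y,z)$ gives $|G'|\lesssim R(n_\varphi s_\psi+s_\varphi n_\psi)$, which suffices.

For the third term, \eqref{pois} gives in the same way
$$
\langle\Po_Rk,\psi\rangle=\int_\I(kG_1+k'G_2),\qquad |G_1|\lesssim s_\psi/R,\quad|G_2|\lesssim s_\psi,\quad|G_2'|\lesssim n_\psi .
$$
Write $k=fq_\varphi+k_1$, so that $k_1'=\xi Z_\varphi-cR\vartheta$. After an integration by parts, $fq_\varphi$ contributes at most $C\int|\xi|s_\varphi n_\psi$. Next, $\|k_1'\|_{L^1}\lesssim\|\xi\|\|\nabla\varphi\|$. The same bound holds for $\|k_1\|_{L^\infty}$, because $k_1(0)=0$ in the even case and because $\int k/R=0$ in the other case. So $k_1$ contributes at most $C\|\xi\|\|\nabla\varphi\|[\psi]$.
\end{proof}

\section{The system differentiated in time}\label{S4}
We write $u=T_{R(t)}v(t)$ and set
$$
A=T_R\dot v,\qquad W=Z_A,\qquad K\varphi=\K(b,\varphi),\qquad\Q=D^2T_R[R_t,R_t]v .
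$$
By Lemma \ref{L31},
$$
\dot u=A+Ku,\qquad R_{tt}=W-\lambda\vartheta,\qquad\lambda=\int_\I R_t^2\Big/\int_\I R\vartheta .
$$
Our main quantities are
$$
E=1+\|A\|^2+m\|W\|^2+e_0(R_t,R_t),\qquad H=1+\|R_t\|_{H^2}.
$$
In what follows, constants may depend on the bound \eqref{apriori} and on a lower bound for $\int R\vartheta$. In particular $H+\|R_{tt}\|\lesssim E^{1/2}$.

The results of this section apply to strong solutions and to \emph{Galerkin solutions}. For the latter, $v(t)$ lies in a fixed finite-dimensional subspace $V_j$ of $\{v\in\mathbf V_1\,;\,Z_v\in H^2\}$, and \eqref{var} is only required for $\varphi\in T_{R(t)}V_j$. They also satisfy \eqref{energy} and \eqref{apriori}.

\begin{Proposition}\label{P41}
The function $E$ coincides almost everywhere with an absolutely continuous function, and
\begin{equation}\label{ident}
\frac12\dot E+a(A,A)+\gamma\|W'\|^2+J_1+J_2+J_3=O(E),
\end{equation}
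where
\begin{align*}
J_1&=a(Ku,A)+a(u,KA)+O\Big(\int_\I\omega\,n_un_A\Big),\\
J_2&=\langle KA,A+\dot u\rangle+\langle\K(R_{tt}/R,u),A\rangle+\langle\Q,A\rangle+\langle b(2\dot u-A),A\rangle,\\
J_3&=\langle(\dot u-R_{tt}y)\cdot\nabla u,A\rangle+\langle\widetilde u\cdot\nabla\dot u,A\rangle+\langle\widetilde u\cdot\nabla u,KA\rangle+O\Big(\int_{\F_R}\omega|\widetilde u||\nabla u||A|\Big).
\end{align*}
The implied constants do not depend on $\min R$.
\end{Proposition}
\begin{proof}
Consider first a Galerkin solution, which is smooth in time. Take $\varphi=T_{R(t)}w$ in \eqref{var}, with $w$ fixed, so that $\dot\varphi=K\varphi$. Differentiate in time using \eqref{dot}, and then choose $w=\dot v(t)$. Since
$$
\ddot u=\dot A+KA+\K(R_{tt}/R,u)+\Q,
$$
the fluid terms give $\frac12\frac{d}{dt}\|A\|^2+a(A,A)+J_1+J_2+J_3$. The wall terms give
$$
\int_\I(mR_{ttt}W+\gamma R_{tt}'W')+e_0(R_t,W)-\frac{\int R_tW}{\int R\vartheta}\Big(\int_\I(mR_{tt}\vartheta+\gamma R_t'\vartheta')+e(R,\vartheta)\Big).
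$$
We substitute $R_{tt}=W-\lambda\vartheta$ and use $|\lambda|\lesssim1$, $|\dot\lambda|\lesssim E^{1/2}$. This proves \eqref{ident}.

For a strong solution we use difference quotients. Let $V=\mathbf V_1$; if $\gamma>0$, we also require $Z_v\in H^1$ and include this in the norm. By \eqref{class} and Lemma \ref{L31}, $v\in H^1(0,T;V)$. Equation \eqref{var} has the form
$$
\mathfrak m_t(\dot v,w)+g_t(w)+e_0(R,Z_w)=0,\qquad \mathfrak m_t(w,w)=\|T_Rw\|^2+m\|Z_{T_Rw}\|^2 .
$$
The symmetric form $\mathfrak m_t$ on $V$ is Lipschitz in $t$. Moreover $g\in H^1(0,T;V')$, by Lemma \ref{L31} and \eqref{tri}. Apply the difference quotient $D_\tau$ in time and take $w=D_\tau v$, whose trace is in $H^2$. We obtain
\begin{multline*}
\frac12\frac{d}{dt}\big[\mathfrak m_{t+\tau}(D_\tau v,D_\tau v)+e_0(D_\tau R,D_\tau R)\big]\\
=\frac12\dot{\mathfrak m}_{t+\tau}(D_\tau v,D_\tau v)-(D_\tau\mathfrak m)(\dot v,D_\tau v)-(D_\tau g)(D_\tau v)-e_0(D_\tau R,\vartheta)\,D_\tau\big(c_R(Z_v)\big).
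\end{multline*}
As $\tau\to0$, the bracket converges to $E-1$ and the right-hand side converges, both in $L^1$. The limit is the identity computed above.
\end{proof}

We first estimate these terms when the radius is bounded from below.

\begin{Proposition}\label{P42}
Assume $R\geq r_0>0$. Let $N=1+\|\nabla u\|$ and $N_0=1+\|\nabla u\|_{L^2(\{r<r_0/4\})}$. Then, with constants depending also on $r_0$,
\begin{equation}\label{nondeg}
\dot E+\frac\nu2\|\nabla A\|^2+\gamma\|W'\|^2\lesssim(N^2+N_0^4)E,\qquad N^2\lesssim E^{1/2}.
\end{equation}
\end{Proposition}
\begin{proof}
We have $\omega\lesssim H$. By \eqref{defK}, \eqref{defk} and \eqref{nK}, $\|K\varphi\|\lesssim H\|\varphi\|$ and $\|\nabla K\varphi\|\lesssim H\|\nabla\varphi\|$. Set $\Lambda=\|\nabla A\|+NE^{1/2}$. Then
$$
\|A\|+\|\dot u\|\lesssim E^{1/2},\qquad\|\nabla A\|+\|\nabla\dot u\|\lesssim\Lambda ,
$$
and \eqref{energy} gives $N^2\lesssim E^{1/2}$. It also follows that $|J_1|\lesssim NE^{1/2}\Lambda$.

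Agmon's inequality in $z$ gives $[\varphi]\lesssim\|\varphi\|^{1/2}\|\nabla\varphi\|^{1/2}$. Recall that $\|R_t\|\lesssim1$. By \eqref{tri}, the first and last terms of $J_2$ are thus $O(E^{1/4}\Lambda^{3/2})$, and the second is $O(NE^{1/2}\Lambda)$. For the third, Lemma \ref{L31} gives $\|\Q\|\lesssim\|R_t\|_{H^1}^2N\lesssim NE^{1/2}$.

The parts of $J_3$ containing $R_{tt}y$ or $R_ty$ are bounded by
$$
\|R_{tt}\|N[A]+\|R_t\|\big(\Lambda[A]+N[KA]+HN[A]\big)\lesssim NE^{1/2}\Lambda+E^{1/4}\Lambda^{3/2}.
$$
For the other parts, we use the three-dimensional Sobolev inequalities in $\{r<r_0/4\}$. In the complement, axisymmetry allows us to use the two-dimensional inequality $\|\psi\|_{L^4}^2\lesssim\|\psi\|\|\nabla\psi\|$. We get
$$
\big\||u||\psi|\big\|\lesssim(N_0+N^{1/2})\|\psi\|^{1/2}\|\nabla\psi\|^{1/2},\qquad
|\langle\dot u\cdot\nabla u,A\rangle|\lesssim N_0E^{1/4}\Lambda^{3/2}+NE^{1/2}\Lambda .
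$$
We apply the first bound to $\psi=A$ and $\psi=KA$, and we use $HN\lesssim NE^{1/2}\leq\Lambda$. Altogether,
$$
|J_1|+|J_2|+|J_3|\lesssim(N_0+N^{1/2})E^{1/4}\Lambda^{3/2}.
$$
Young's inequality and \eqref{korn} end the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}
\subsection{Local existence}
We work with a larger class of data, in order to restart the solution later. Assume $R^0,R^1\in H^2$, $R^0>0$, $u^0\in\mathbf V_{R^0}$, $Z_{u^0}=R^1$, and that for all test fields
\begin{equation}\label{compat}
\Big|\langle u^0\cdot\nabla u^0,\varphi\rangle+a(u^0,\varphi)+\gamma\int_\I(R^1)'Z_\varphi'+e(R^0,Z_\varphi)\Big|\leq M_0\big(\|\varphi\|+\|Z_\varphi\|\big).
\end{equation}
An integration by parts shows that \eqref{data} implies \eqref{compat}.

Take $V_j=\Po_1Q_j\oplus U_j$, where $Q_j$ and $U_j$ are increasing finite-dimensional spaces. The $Q_j$ contain the constants and have dense union in $H^3(\I)$. The $U_j$ have dense union in $\{w\in\mathbf V_1\,;\,q_w=0\}$. We choose them so that $V_j$ contains $T_{R^0}^{-1}u^0$. The Galerkin problem, with the exact initial data, is a smooth differential equation for $(R,v)\in H^2(\I)\times V_j$. Testing it at $t=0$ with $A$, we find
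\begin{equation}\label{E0}
E(0)^{1/2}\lesssim1+M_0+\|R^1\|_{H^2}^2+\|R^1\|_{H^2}\|\nabla u^0\|+\|\K(R^1/R^0,u^0)\| ,
\end{equation}
with a constant independent of $j$ and of $\min R^0$.

By \eqref{apriori}, the radius stays above $\frac12\min R^0$ for a time independent of $j$. There \eqref{nondeg} gives $\dot E\lesssim E^2$. Hence the Galerkin solutions $(R_j,u_j)$ are bounded in the class \eqref{class} on an interval $[0,T]$. The time $T$ depends only on $\min R^0$ and on the bounds \eqref{apriori} and \eqref{E0}. We extract a weakly-$*$ convergent subsequence, with limit $(R,u)$.

We claim that $R_j(t)\to R(t)$ strongly in $H^2$ for each $t$. Let $\Pi_j$ be the $H^2$-orthogonal projection onto $\{q'\,;\,q\in Q_j\}\oplus\mathbb R\vartheta$. This space contains $R_j(t)-R^0$, so we can write
$$
\xi_j:=R_j(t)-R^0-\Pi_j(R(t)-R^0)=-q_j'+\lambda_j\vartheta,\qquad q_j\in Q_j,\quad\int_\I q_j=0 .
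$$
By compactness $\xi_j\to0$ in $H^1$, hence $\lambda_j\to0$ and $q_j\to0$ in $H^2$. The test field $T_{R_j}\Po_1q_j$ thus tends to zero in $H^1$, and its trace is $\xi_j+o(1)\vartheta$. Equation \eqref{var} gives $\int R_j''\xi_j''\to0$, which proves the claim.

Consequently $T_{R_j(t)}\to T_{R(t)}$ in norm. Moreover $u_j(t)\to u(t)$ weakly in $H^1$ and strongly in $L^4$, and $\partial_tR_j\to R_t$ uniformly. We can thus pass to the limit in \eqref{var}, integrated against test functions of time, and $(R,u)$ is a strong solution. By lower semicontinuity, $E(0^+)$ satisfies \eqref{E0}.

\subsection{Uniqueness}
Let $(R_i,T_{R_i}v_i)$, $i=1,2$, be strong solutions with the same data. Constants may now depend on their norms. We set
$$
\xi=R_1-R_2,\qquad\varphi_i=T_{R_i}(v_1-v_2),\qquad Z=Z_{\varphi_1},\qquad\Delta=(T_{R_1}-T_{R_2})v_2 ,
$$
so that $u_1-u_2=\varphi_1+\Delta$ in $\F_1$. By Lemma \ref{L31}, $\|\nabla\Delta\|\lesssim\|\xi\|_{H^2}$ and $\|\nabla(\varphi_1-\varphi_2)\|\lesssim\|\xi\|_{H^2}\|\nabla\varphi_1\|$. The traces of these two fields are multiples of $\vartheta$. In particular $\xi_t=Z+\lambda_0\vartheta$, with $|\lambda_0|\lesssim\|\xi\|$ and $|\dot\lambda_0|\lesssim\|\xi\|+\|\xi_t\|$. Also,
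$$
\dot\Delta=DT_{R_1}[\xi_t]v_2+(T_{R_1}-T_{R_2})\dot v_2+(DT_{R_1}-DT_{R_2})[\partial_tR_2]v_2 ,
$$
and \eqref{tri} gives
$$
|\langle\dot\Delta,\varphi_1\rangle|\lesssim\|\xi_t\|\|\nabla\varphi_1\|+(1+\|\nabla\dot v_2\|)\|\xi\|_{H^2}\|\varphi_1\| .
$$
We test the $i$-th equation with $\varphi_i$ and subtract. Replacing, in the second equation, $\varphi_2$ by $\varphi_1$ and the metric of $R_2$ by that of $R_1$ costs $O(\|\xi\|_{H^2}\|\nabla\varphi_1\|)$. The difference of the convective terms is
$$
O\big(\|\varphi_1\|^{1/2}\|\nabla\varphi_1\|^{3/2}+(\|\xi\|_{H^2}+\|\xi_t\|)\|\nabla\varphi_1\|\big).
$$
We absorb $\|\nabla\varphi_1\|$ by means of \eqref{korn}. Thus $Y=\|\varphi_1\|^2+m\|Z\|^2+e_0(\xi,\xi)+\|\xi\|^2$ satisfies $\dot Y\lesssim(1+\|\nabla\dot v_2\|)Y$, and $Y=0$.

In particular, even data give even solutions.

\subsection{Continuation}
Suppose that $T_{\max}<\infty$ and that $\min R$ does not tend to zero. By \eqref{apriori}, $R\geq r_0>0$ on $[0,T_{\max})$.

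We use Serrin's interior theorem \cite{Ser}: a local weak solution of the Navier-Stokes system in $L^\infty L^2\cap L^2H^1\cap L^aL^p$, with $2/a+3/p<1$, is smooth in space, with locally bounded derivatives. It applies for $0<t<T_{\max}$, since $u\in L^\infty_{\rm loc}L^6$. Hence $\Omega=(\partial_zu_r-\partial_ru_3)/r$ is smooth in space inside the tube, and
$$
\partial_t\Omega+u\cdot\nabla\Omega=\nu\Big(\Delta\Omega+\frac2r\partial_r\Omega\Big).
$$
Let $\chi(r)$ be a cut-off equal to $1$ for $r\leq r_0/2$ and to $0$ for $r\geq3r_0/4$. We multiply by $\chi^2\Omega$ and integrate. The term on the axis has a favourable sign. On the support of $\chi'$ we have $|\Omega|\lesssim|\nabla u|$, and the two-dimensional $L^4$ inequality is available. Therefore
$$
\frac12\frac{d}{dt}\|\chi\Omega\|^2+\nu\|\nabla(\chi\Omega)\|^2\lesssim N^2+N^{3/2}\|\chi\Omega\|^{1/2}\|\nabla(\chi\Omega)\|^{1/2}.
$$
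This gives $\frac{d}{dt}\|\chi\Omega\|^2\lesssim N^2(1+\|\chi\Omega\|^2)$. Since $N^2$ is integrable, $\|\chi\Omega\|$ stays bounded as $t\to T_{\max}$. By the interior div-curl estimate, so does $N_0$.

Now \eqref{nondeg} and Gr\"onwall's lemma bound $E$ up to $T_{\max}$. By \eqref{var}, the state at almost every time satisfies \eqref{compat} with a uniform constant. Restarting close to $T_{\max}$ extends the solution, a contradiction. Theorem \ref{T1} is proved.\qed

\section{Estimates in the presence of a thin neck}\label{S6}
In this section we consider an even strong solution whose data satisfy \eqref{compat} and
\begin{equation}\label{size}
\|R^1\|_{H^2}+\|\nabla u^0\|+M_0\leq M .
\end{equation}
We take $z\in[-\pi,\pi]$ and set
$$
\sigma(t)=R(t,0)^{1/2},\qquad\sigma_0=\sigma(0)\leq1/4,\qquad d=(\sigma^2+z^2)^{1/2}.
$$
We assume that on an interval $[0,t_1)$
\begin{equation}\label{boot}
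\|R''-\cos\|_{L^\infty}\leq\frac15,\qquad-2\leq\dot\sigma\leq-\frac12 .
\end{equation}
\emph{All constants now depend only on $M$ and on the coefficients of \eqref{sys}.} We write $\PE$ for any quantity $CE^p$, where $p$ is an absolute exponent.

Since $R$ and $R_t$ are even, \eqref{boot} gives
\begin{equation}\label{shape}
\sigma^2+\frac{z^2}{10}\leq R\leq d^2,\quad|R'|\lesssim|z|,\quad|R_t'|\lesssim H|z|^{1/2},\quad|R_t-2\sigma\dot\sigma|\lesssim H|z|^{3/2}.
\end{equation}
It follows that
$$
\omega+d|b'|\lesssim\varpi:=\sigma d^{-2}+Hd^{-1/2}.
$$
As functions of $|z|$, $\varpi$ decreases and $\varpi d^3$ increases. Moreover $\varpi d\lesssim H$.

The flux of an even field is odd. Hence, with $\Sigma(z)=\int_0^zR$,
\begin{equation}\label{flux}
q_u=-\int_0^zRR_t=-2\sigma\dot\sigma\,\Sigma+O(H|z|^{5/2}d^2),\qquad|q_u|\lesssim\sigma d^3+Hd^{9/2}.
\end{equation}
We write $g^*(z)=z^{-1}\int_0^z|g|$ and recall Hardy's inequality $\|g^*\|\leq2\|g\|$.

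\subsection{Estimate of the accelerations}
\begin{Lemma}\label{L61}
For even $\varphi\in\mathbf V_R$,
\begin{equation}\label{KD}
n_{K\varphi}\lesssim\varpi(n_\varphi+n_\varphi^*)+(H+|R_t''|)\|\nabla\varphi\|,\qquad
\|K\varphi\|+\|R^{1/2}\nabla K\varphi\|\lesssim H\|\nabla\varphi\| .
\end{equation}
Moreover $\|\nabla u\|+\|\dot u\|+\|R\Q\|\leq\PE$ and $E(0^+)\lesssim1$.
\end{Lemma}
\begin{proof}
In \eqref{defk} we have $|c|\lesssim H\|\nabla\varphi\|$, $k(0)=0$ and $|b'q_\varphi|\lesssim\varpi d^3n_\varphi$. Since $\varpi d^3$ increases and $\vartheta=0$ on $[-1,1]$, we get $|k|/R^2\lesssim\varpi n_\varphi^*+|c|$. So \eqref{nK} gives the first bound in \eqref{KD}. The second follows from $\varpi d\lesssim H$ and \eqref{slice}. Used at $t=0$ in \eqref{E0}, it gives $E(0^+)\lesssim1$.

Next, $\|\dot u\|+\|bu\|\lesssim E^{1/2}(1+\|\nabla u\|)$, so \eqref{energy} yields $\|\nabla u\|\lesssim E^{1/2}$. Finally, we apply \eqref{second} with $R\omega\lesssim H$. The odd function $I_2$ vanishes on $[-1,1]$ and is $O(H^2\|\nabla u\|)$ in $W^{1,\infty}$. Hence $\|R\Q\|\lesssim H^2\|\nabla u\|$.
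\end{proof}

The next lemma shows that little of the dissipation takes place in the neck.

\begin{Lemma}\label{L62}
We have $\|n_u/R\|^2\lesssim\sigma^{-3}+\PE\sigma^{-2}$.
\end{Lemma}
\begin{proof}
Write $u=\Po_Rq_u+w$, so that $w$ has zero flux and zero trace. Let $X$, $L$, $Y$ be the $L^2$ norms of $n_u/R$, $n_{\Po_Rq_u}/R$, $n_w/R$. By \eqref{npois}, \eqref{shape} and \eqref{flux},
$$
L^2\lesssim\int_\I\big(\sigma^2d^{-6}+H^2d^{-3}\big)\lesssim\sigma^{-3}+H^2\sigma^{-2}.
$$
We test \eqref{var} with $\varphi=R^{-2}\star w$, whose trace is zero. By \eqref{pois} and \eqref{shape}, the norm of $\nabla\varphi-R^{-2}\nabla w$ on a cross-section is $O(R^{-3/2}n_w)$. Thus $\|\varphi\|+\|R\nabla\varphi\|\lesssim Y$, and by \eqref{korn},
$$
a(u,\varphi)\geq\nu Y^2-\nu LY-C\|R^{-1/2}\nabla u\|Y .
$$
By \eqref{conv} with $\theta=-1/2$,
$$
|\langle\dot u+\widetilde u\cdot\nabla u,\varphi\rangle|\leq\PE\big(1+\|R^{-1/2}\nabla u\|\big)Y .
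$$
Since $\|R^{-1/2}\nabla u\|^2\leq X\|\nabla u\|$, we obtain $X\leq L+Y\leq2L+\PE(1+X^{1/2})$. Hence $X\lesssim L+\PE$.
\end{proof}

\begin{Proposition}\label{P63}
If $\sigma_0$ is small enough, depending on $M$, then on $[0,t_1)$
\begin{equation}\label{log}
E\lesssim1+\log(\sigma_0/\sigma).
\end{equation}
\end{Proposition}
\begin{proof}
Let $\Theta=\|\varpi n_u\|+H\|\nabla u\|$ and $\Lambda=1+\|\nabla A\|+\Theta$. Since $\varpi$ decreases, $\varpi n_u^*\leq(\varpi n_u)^*$. So \eqref{KD} gives $\|\nabla Ku\|\lesssim\Theta$, and hence $\|\nabla\dot u\|\lesssim\Lambda$. Applied to $A$, it gives $\int n_un_{KA}\lesssim\Theta\|\nabla A\|$. Therefore
$$
|J_1|\lesssim\Theta\|\nabla A\| .
$$
Each term of $J_2$ is bounded by $\PE\Lambda$. For the first we use \eqref{KD}, for the second \eqref{tri}, and for the last two Lemma \ref{L61} and $\|A/R\|\lesssim\|\nabla A\|$.

In $J_3$, the parts containing $R_{tt}y$ or $R_ty$ are bounded by
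$$
\|R_{tt}\|\|\nabla u\|[A]+H\big(\Lambda\|A\|+\|\nabla u\|\|KA\|+\|\nabla u\|\|\omega A\|\big)\leq\PE\Lambda .
$$
Interpolation between $L^2$ and $L^6$ gives
$$
|\langle\dot u\cdot\nabla u,A\rangle|+|\langle u\cdot\nabla\dot u,A\rangle|\lesssim\|\nabla u\|\|\dot u\|_{L^4}\|A\|_{L^4}+\|u\|_{L^6}\Lambda\|A\|_{L^3}\leq\PE\Lambda^{3/2}.
$$
The two remaining parts are $O(H\|\nabla u\|^2\|\nabla A\|)$, by \eqref{conv}, \eqref{KD} and $R^{1/2}\omega\lesssim H$.

From \eqref{ident}, \eqref{korn} and Young's inequality we deduce $\dot E\lesssim\|\varpi n_u\|^2+\PE$. By H\"older's inequality and Lemma \ref{L62},
$$
\|\varpi n_u\|^2\lesssim\sigma^2\|n_u/R\|^2+H^2\|n_u\|^{3/2}\|n_u/R\|^{1/2}\lesssim\sigma^{-1}+\PE\sigma^{-3/4}.
$$
We have thus shown that
$$
\dot E\leq C\sigma^{-1}+CE^p\sigma^{-3/4}.
$$
Set $\ell=1+\log(\sigma_0/\sigma)$. Since $\dot\sigma\leq-1/2$, for $\theta<1$ we have
\begin{equation}\label{integr}
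\int_0^{t_1}\ell^p\sigma^{-\theta}\,dt\leq2\int_0^{\sigma_0}\big(1+\log(\sigma_0/s)\big)^ps^{-\theta}\,ds=C_{p,\theta}\,\sigma_0^{1-\theta}.
\end{equation}
Let $C_1=E(0^+)+2C+1$. As long as $E\leq C_1\ell$, we get $E\leq(C_1-1)\ell+CC_1^pC_{p,3/4}\,\sigma_0^{1/4}$. For small $\sigma_0$, a continuity argument gives \eqref{log}.
\end{proof}

\subsection{The equation of the neck}
For an even function $Z\in H^2(\I)$, we set $\widetilde Z=Z-c_R(Z)\vartheta$ and $q^Z=-\int_0^zR\widetilde Z$.

\begin{Lemma}\label{L64}
For almost every $t<t_1$,
\begin{equation}\label{lub}
\Big|16\nu\int_\I\frac{q^Zq_u}{R^4}+\alpha_1\int_\I R''Z''\Big|\leq\PE\big(\|Z\|+\|RZ'\|\big).
\end{equation}
Moreover $\|R'''\|\leq\PE$.
\end{Lemma}
\begin{proof}
We test \eqref{var} with $\varphi=\Po_Rq^Z$, whose trace is $\widetilde Z$. We have $|c_R(Z)|\lesssim\|Z\|$ and $|q^Z|\lesssim d^3\widetilde Z^*$. From \eqref{pois} we get
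$$
\|\varphi\|\lesssim\|Z\|,\qquad\|R\varphi\|_{L^\infty}\lesssim\|Z\|+\|RZ'\| .
$$
Since $|\langle u\cdot\nabla u,\varphi\rangle|\lesssim\|\nabla u\|^2\|R\varphi\|_{L^\infty}$, the first term of \eqref{var} is bounded by the right-hand side of \eqref{lub}. The wall terms equal $\alpha_1\int R''Z''+O(\PE\|Z\|)$.

For the viscous term we use \eqref{korn}. On a cross-section, all the entries of $\nabla\varphi$ except $\partial_r\varphi_3$ have norm $O(|q^Z|d^{-3}+|\widetilde Z|+R|\widetilde Z'|)$. By Hardy's inequality, their contribution is also bounded by the right-hand side of \eqref{lub}. The remaining entry is $\partial_r\varphi_3=-8q^Zr/R^4$, and
$$
\int_0^R\partial_ru_3\,\partial_r\varphi_3\,r\,dr=\frac{16\,q^Zq_u}{R^4}.
$$
This proves \eqref{lub}.

If $Z(0)=0$, then $\|q^Z/R^2\|\lesssim\|(\widetilde Z/z)^*\|\lesssim\|Z'\|$. Also $\|q_u/R^2\|\lesssim\|\nabla u\|$. Thus $|\int R''Z''|\leq\PE\|Z'\|$. This inequality is unchanged when a constant is added to $Z$, so it holds for all even $Z$. As $R$ is even, the last assertion follows.
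\end{proof}

We fix an even $Z_1\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and we write $Z_\mu(z)=Z_1(z/\mu)$. The half-curvature of the neck and the elastic force acting on it are
$$
\kappa(t)=\frac12R''(t,0)\in\Big[\frac25,\frac35\Big],\qquad F(t)=\alpha_1\int_\I R''Z_{\mu(t)}'',\qquad\text{with }\mu=\sigma^{1/2}.
$$

\begin{Proposition}\label{P65}
Almost everywhere on $(0,t_1)$,
\begin{equation}\label{ode}
\Big|\frac{40\pi\nu}{9}\,\kappa^{-3/2}\dot\sigma+F\Big|\leq\PE\sigma^{1/4},\qquad|\dot F|\leq\PE\sigma^{-3/4}.
\end{equation}
\end{Proposition}
\begin{proof}
We apply \eqref{lub} to $Z=Z_\mu$ and to $Z=\mu\partial_\mu Z_\mu$. In both cases $\|Z\|+\|RZ'\|\lesssim\mu^{1/2}=\sigma^{1/4}$ and $|q^Z|\lesssim\mu^3$. By \eqref{flux},
$$
\int_{|z|>\mu}\frac{|q^Zq_u|}{R^4}\lesssim\mu^3\int_\mu^\pi\big(\sigma z^{-5}+Hz^{-7/2}\big)dz\lesssim H\sigma^{1/4}.
$$

For $Z=\mu\partial_\mu Z_\mu$, the flux $q^Z$ vanishes on $(-\mu,\mu)$. So $|\int R''\mu\partial_\mu Z_\mu''|\leq\PE\sigma^{1/4}$, and
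$$
|\dot F|\lesssim H\mu^{-3/2}+\frac{|\dot\mu|}{\mu}\PE\sigma^{1/4}\leq\PE\sigma^{-3/4}.
$$

For $Z=Z_\mu$, we have $q^Z=-\Sigma$ on $(-\mu,\mu)$. Then \eqref{flux} gives
$$
\int_{|z|<\mu}\frac{q^Zq_u}{R^4}=2\sigma\dot\sigma\int_{|z|<\mu}\frac{\Sigma^2}{R^4}+O(H\mu^{1/2}).
$$
Since $\|R'''\|\leq\PE$, we have $R=\sigma^2+\kappa z^2+O(\PE|z|^{5/2})$. Both $R$ and this parabola are comparable to $d^2$. Replacing one by the other therefore changes $\Sigma^2/R^4$ by $O(\PE d^{-3/2})$. Extending the integral to $\mathbb R$ adds $O(1/\mu)$. Hence
$$
\int_{|z|<\mu}\frac{\Sigma^2}{R^4}=\frac{1}{\sigma\kappa^{3/2}}\int_{\mathbb R}\frac{(x+x^3/3)^2}{(1+x^2)^4}\,dx+O(\PE\sigma^{-1/2})
=\frac{5\pi}{36\,\sigma\kappa^{3/2}}+O(\PE\sigma^{-1/2}).
$$
Inserting this into \eqref{lub} gives the first inequality of \eqref{ode}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S7}
We prove the following more precise statement.

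\begin{Proposition}\label{P71}
For every $M$ there is $\sigma_*>0$ with the following property. Assume that even data satisfy \eqref{data}, \eqref{compat}, \eqref{size} and
\begin{equation}\label{crit}
\sigma_0=R^0(0)^{1/2}<\sigma_*,\qquad\|(R^0)''-\cos\|_{L^\infty}<\frac1{10},\qquad\Big|\frac{R^1(0)}{2\sigma_0}+1\Big|<\frac14 .
\end{equation}
Then $T_{\max}\leq2\sigma_0$, and assertions 1 and 2 of Theorem \ref{T2} hold.
\end{Proposition}
\begin{proof}
By \eqref{class} and Remark \ref{Rreg}, the quantities $\dot\sigma$, $F$ and $R''\in C^0(\I)$ depend continuously on $t\in[0,T_{\max})$. Let $[0,t_1)\subset[0,T_{\max})$ be the largest interval on which \eqref{boot} holds. By \eqref{crit}, $t_1>0$. Since $\dot\sigma\leq-1/2$, we have $t_1\leq2\sigma_0$. Proposition \ref{P63} gives $\PE\lesssim\ell^p$ on this interval. Note that $\ell^p\sigma^\theta\lesssim\sigma_0^\theta$ for $\theta>0$.

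We first control the shape. Let $\eta_\sigma$ be a standard mollifier in $z$ at scale $\sigma(t)$. Lemma \ref{L64} gives
$$
\|R''-\eta_\sigma*R''\|_{L^\infty}\leq\PE\sigma^{1/2},\qquad
\|\partial_t(\eta_\sigma*R'')\|_{L^\infty}\lesssim\sigma^{-1/2}\big(\|R_t''\|+\|R'''\|\big)\leq\PE\sigma^{-1/2}.
$$
With \eqref{integr}, we obtain
\begin{equation}\label{curv}
\|R''(t)-(R^0)''\|_{L^\infty}\lesssim\sigma_0^{1/2}\qquad(0\leq t<t_1).
\end{equation}

We next control the closing speed. By \eqref{ode} and \eqref{integr}, $|F(t)-F(0)|\lesssim\sigma_0^{1/4}$. By continuity, the first inequality of \eqref{ode} holds for every $t\in[0,t_1)$, with $C\ell^p$ in place of $\PE$. So $\kappa^{-3/2}\dot\sigma$ stays within $C\sigma_0^{1/4}$ of its initial value. With \eqref{curv}, this gives
$$
|\dot\sigma(t)-\dot\sigma(0)|\lesssim\sigma_0^{1/4}.
$$

For $\sigma_*$ small, the inequalities \eqref{boot} therefore hold with a uniform margin, and $t_1=T_{\max}=:T$. By \eqref{shape}, $\min R=\sigma^2$. Theorem \ref{T1} now shows that $\sigma(t)\to0$ as $t\to T$.

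The derivatives $\partial_t(\eta_\sigma*R'')$ and $\dot F$ are integrable on $(0,T)$, and $\ell^p\sigma^{1/4}\to0$. Hence $R''(t)$ converges uniformly, which gives assertion 1 by \eqref{shape}. Also $F$ converges, so by \eqref{ode} $\dot\sigma$ has a limit $-\sqrt{c_1}\in[-2,-1/2]$. This is the first part of \eqref{rate}.

Finally, at the point $z=\sigma(t)$ and for $t$ close to $T$, \eqref{flux} gives $q_u\geq\sigma^4/2$. On the other hand, $|q_u|\lesssim R^3\|\nabla u\|_{L^\infty}$ because $u_3=0$ on the wall. Thus $\|\nabla u\|_{L^\infty}\gtrsim\sigma^{-2}$.
\end{proof}

In Appendix \ref{SA} we construct, for each $\sigma_0\in(0,1/4]$, smooth even data with $R^0(0)=\sigma_0^2$. They satisfy \eqref{data}, the last two conditions of \eqref{crit}, and \eqref{compat}, \eqref{size} with $M$ \emph{independent of $\sigma_0$}. We apply Proposition \ref{P71} with $M+1$ and choose $\sigma_0<\sigma_*$. The hypotheses persist under small even perturbations in $H^4\times H^2\times H^2$; for $M_0$, this is read off from \eqref{resid}. Theorem \ref{T2} is proved.\qed

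\appendix
\section{Construction of the initial data}\label{SA}
The idea is to make the initial bending force balance the lubrication pressure in the neck. We write $\sigma=\sigma_0$ and $d=(\sigma^2+z^2)^{1/2}$. All constants are independent of $\sigma$.

\paragraph{The wall.}
For a smooth even function $R$ comparable to $d^2$, we define
$$
V[R]=-2\sigma\big(1-c_R(1)\vartheta\big),\qquad q[R]=-\int_0^zR\,V[R],\qquad p_0[R]=16\nu\int_z^\pi\frac{q[R]}{R^4}.
$$
The flux $q[R]$ is odd and periodic, so $p_0[R]$ is even, periodic and smooth. We have $|q[R]|\lesssim\sigma|z|d^2$ and $|p_0[R]|\lesssim\sigma d^{-4}$.

Let $\bar R=\sigma^2+1-\cos z$, and let $g$ solve
$$
\alpha_1g''''=\bar R\,p_0[\bar R]\quad\text{on }(-\pi,\pi),\qquad g(0)=g'(0)=g''(0)=g'''(0)=0 .
$$
The right-hand side is $O(\sigma d^{-2})$, hence bounded in $L^1$. So $g$ is even and $|g^{(i)}|\lesssim|z|^{3-i}$ for $i\leq3$. We can therefore fix $\varepsilon\in(0,1/2)$, independent of $\sigma$, such that
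$$
R^0=\bar R+gZ_\varepsilon\qquad\text{satisfies}\qquad\|(R^0)''-\cos\|_{L^\infty}\leq1/20 .
$$
We set
$$
R^1=V[R^0],\qquad q=q[R^0],\qquad p_0=p_0[R^0],\qquad u^0=\Po_{R^0}q .
$$
These data are smooth and even, they satisfy \eqref{data}, and $R^0(0)=\sigma^2$, $R^1(0)=-2\sigma$, $\|R^1\|_{H^2}\lesssim\sigma$.

Since $|R^0-\bar R|\lesssim|z|d^2$, the integrands defining $p_0$ and $p_0[\bar R]$ differ by $O(\sigma z^2d^{-6})$. Hence $|R^0p_0-\bar Rp_0[\bar R]|\lesssim\sigma/d\leq1$. The errors due to the cut-off $Z_\varepsilon$ are also bounded. Thus
\begin{equation}\label{balance}
\|\alpha_1(R^0)''''-R^0p_0\|_{L^\infty}\lesssim1 .
\end{equation}

\paragraph{The fluid.}
We now drop the superscript $0$. By \eqref{pois},
$$
u_3=\frac{4q}{R^2}-\frac{4q}{R^4}r^2,\qquad u_r=-2r\Big(\frac q{R^2}\Big)'+r^3\Big(\frac q{R^4}\Big)' .
$$
For $i\leq3$ we have $|q^{(i)}|\lesssim\sigma d^{3-i}$ and $|R^{(i)}|\lesssim d^{2-i}$. Hence, for $i\leq2$,
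$$
|\partial_z^iu_3|\lesssim\sigma d^{-1-i},\qquad|\partial_z^iu_r|\lesssim\sigma d^{-i},\qquad|\partial_ru_3|\lesssim\sigma d^{-3},\qquad|\partial_ru_r|+|u_r/r|\lesssim\sigma d^{-2}.
$$
Let $p=p_0-\nu\partial_zu_3$. Using $p_0'=-16\nu q/R^4$ and $\div u=0$, we compute
$$
f:=u\cdot\nabla u-\div\mathbb T(u,p)=u\cdot\nabla u-\nu(\partial_z^2u_r)e_r-2\nu(\partial_z^2u_3)e_3=O(\sigma d^{-3}).
$$
The cross-sections have measure $O(d^4)$, so
$$
\|f\|^2+\|\nabla u\|^2\lesssim\int_\I\sigma^2d^{-2}\lesssim\sigma .
$$
On the wall, the same bounds give $R\,[\mathbb T(u,p)(e_r-R'e_3)]\cdot e_r=-Rp_0+O(\sigma)$.

After an integration by parts, the expression in \eqref{compat} equals
\begin{equation}\label{resid}
\langle f,\varphi\rangle+\int_\I\Big(\alpha_1R''''-\alpha_2R''+\alpha_3(R-R_*)-\gamma(R^1)''+R\,[\mathbb T(u,p)(e_r-R'e_3)]_{|r=R}\cdot e_r\Big)Z_\varphi .
\end{equation}
By \eqref{balance}, the factor multiplying $Z_\varphi$ is bounded. Hence \eqref{compat} and \eqref{size} hold with constants independent of $\sigma_0$.

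\end{document}
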